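\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[title]{appendix}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\mathop{\rm sgn}\nolimits}

\title[Stability threshold of the Couette flow in $L^p$]
{Sharp stability threshold of the planar Couette flow for vorticity in $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a planar incompressible fluid of viscosity $\nu$ close to the Couette flow, when the perturbation of the vorticity has no smoothness. We prove enhanced dissipation and inviscid damping if its $L^p$ norm, $2\le p<\infty$, is below a small multiple of $\nu^{\frac13+\frac1{3p}}$, and we show that this size is optimal. For bounded vorticity the threshold is $\nu^{1/3}$, up to one logarithm. The results known to us give the exponent $1/2$ for rough data, and require two derivatives of the vorticity to reach $1/3$.
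\end{abstract}

\keywords{Navier--Stokes equations, Couette flow, stability threshold, enhanced dissipation, inviscid damping}
\subjclass[2020]{35Q30; 76E05}

\maketitle

\section{Introduction}\label{sec:1}

This paper concerns a viscous incompressible fluid in the cylinder $\bb T\times\bb R$, $\bb T=\bb R/2\pi\bb Z$, whose velocity is a perturbation of the Couette flow $(y,0)$. We determine how large the perturbation can be, in the Lebesgue norms of its vorticity, if it is to relax to a shear flow as fast as the linear theory predicts.

Let $(y,0)+u$ be the velocity and let $\omega=\partial_xu_2-\partial_yu_1$. The Navier--Stokes equations take the form
\begin{equation}\label{NS}
\partial_t\omega+y\partial_x\omega+u\cdot\nabla\omega=\nu\Delta\omega\,.
\end{equation}
We write $\bar\phi$ for the average in $x$ of a function $\phi$, and $\phi_{\ne}=\phi-\bar\phi$. Then $\bar u_2=0$ and
\begin{equation}\label{BS}
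u_{\ne}=(-\partial_y,\partial_x)\Delta^{-1}\omega_{\ne}\,,\qquad
\partial_y\bar u_1=-\bar\omega\,,\qquad
\partial_t\bar u_1=\nu\partial_y^2\bar u_1+\overline{u_2\omega}\,.
\end{equation}
We consider initial data with $\omega_0\in L^2$ and bounded mean velocity. By the classical two-dimensional theory the solution is global, smooth for $t>0$ and continuous in time with values in $L^2$, and the Lebesgue norms of $\omega$ do not increase.

If the term $u\cdot\nabla\omega$ is dropped, $\omega_{\ne}$ decays on the time scale $\nu^{-1/3}$ (\textit{enhanced dissipation}) and $u_{\ne}$ is square integrable in time uniformly in $\nu$ (\textit{inviscid damping}). The \textit{threshold problem} asks, for a given norm, for the smallest $\gamma$ such that both properties persist for all data of size $\ll\nu^\gamma$. We refer to the survey \cite{BGM}.

The answer depends on the norm. In suitable Gevrey classes one can take $\gamma=0$ \cite{BMV}; see \cite{LMZ2} for the other Gevrey classes. In Sobolev spaces, $\gamma\le1/2$ was proved by Bedrossian, Vicol and Wang \cite{BVW}. Masmoudi and Zhao obtained the same exponent for vorticity in $L^2$ with a logarithmic derivative in $x$ \cite{MZ1}, and Li, Masmoudi and Zhao showed that $1/2$ cannot be improved at this level of regularity \cite{LMZ1}. For smoother data $\gamma\le1/3$. This was proved in \cite{MZ2} for vorticity in $H^s$ with $s$ large, and by Wei and Zhang \cite{WZ} for vorticity in $H^2$. These two works use smoothness to make the velocity decay in time. We know of no exponent below $1/2$ for data without smoothness, not even for bounded vorticity.

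Here we show that what lowers the exponent from $1/2$ to $1/3$ is the absence of concentration, and that no derivative is needed. The threshold in $L^p$ is
\[
\gamma=\frac13+\frac1{3p}\,,\qquad 2\le p\le\infty\,.
\]

The method has an analogue in the theory of concentrated vortices. Following \cite{MP}, one localizes the vorticity by studying a mollified mass, whose cutoff moves so that the largest part of the velocity drops out of the flux. Butt\`a, Cavallaro and Marchioro \cite{BCM1,BCM2} refined this scheme in two ways. They run the estimate twice, using the outcome of a first, rough run to improve the second. Then they restart the whole argument on successive time intervals. Our proof has a similar structure, with horizontal layers of width $\nu^{1/3}$ in place of discs around a vortex. Their iteration over the radii is replaced by a summation over the layers, and the motion of the cutoffs has to be constructed, see Eq.~\eqref{Psi}.

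Several ideas are borrowed. The cancellation between layers with different speeds is a discrete form of velocity averaging \cite{GLPS}. The cross term in Eq.~\eqref{cross} is a standard device of hypocoercivity \cite{DMS}. The example proving optimality is a cat's eye, a structure studied in the inviscid case in \cite{LZ}, and we control it by an energy argument in the tradition of Kelvin and Arnold.

\section{Main result}\label{sec:2}

\textit{Notation}. The letters $C$ and $c$ stand for positive absolute constants, whose value may vary. The measure on $\bb T$ is normalized, and $\hat\phi=\hat\phi(k)$ are the Fourier coefficients in $x$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\bb T\times\bb R)$ or of $L^2(\bb T)$, according to the argument. For a sequence $\phi=(\phi_j)_{j\in\bb Z}$ of functions on $\bb T$ we put $\|\phi\|^2=\sum_j\|\phi_j\|^2$.

\begin{theorem}\label{teo1}
There is $c_0>0$ with the following property. Let $0<\nu\le1/2$, $2\le p\le\infty$, and let $\omega_0\in L^2\cap L^p$ satisfy
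\begin{equation}\label{small}
\|\omega_0\|_{L^p}\le\frac{c_0}{\min\{p,|\log\nu|\}}\,\nu^{\frac13+\frac1{3p}}\,.
\end{equation}
Then
\begin{gather}
\label{ED}
\|\omega_{\ne}(t)\|\le C\rme^{-c\nu^{1/3}t}\|\omega_0\|\qquad\forall\,t\ge0\,,\\
\label{ID}
\int_0^\infty\!\rmd t\,\|u_{\ne}(t)\|^2\le C\|\omega_0\|^2\,.
\end{gather}
\end{theorem}

No smallness is required of $\|\omega_0\|$ or of the velocity. The next statement shows that the power of $\nu$ in Eq.~\eqref{small} is optimal.

\begin{theorem}\label{teo2}
For any $\nu>0$ and $0<w\le1/40$ there is a smooth compactly supported $\omega_0\ne0$ such that $\|\omega_0\|_{L^p}\le Cw^{1+\frac1p}$ for all $p\in[2,\infty]$, and
\[
\|\omega_{\ne}(t)\|\ge c\|\omega_0\|\qquad\forall\,t\in\Big[0,\frac{w^2}{4\nu}\Big]\,.
\]
\end{theorem}

Indeed, for $w=\Lambda\nu^{1/3}$ the datum has size at most $C\Lambda^2\nu^{\frac13+\frac1{3p}}$, and $\omega_{\ne}$ persists up to the time $\Lambda^2\nu^{-1/3}/4$. Whatever the constants in Eq.~\eqref{ED}, that estimate fails for $\Lambda$ large and $\nu$ small. Thus the threshold is determined up to a constant for each finite $p$. For $p=\infty$ it lies between $c\,\nu^{1/3}/|\log\nu|$ and $C\nu^{1/3}$, and we do not know whether the logarithm is necessary.

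By the Sobolev embeddings, Theorem \ref{teo1} gives $\gamma\le\frac12-\frac s6$ for vorticity in $H^s$ with $0\le s<1$. For $s\ge1$ it gives the size $\nu^{1/3}$ up to a power of $|\log\nu|$. We do not claim that these Sobolev exponents are optimal for $s>0$. For smooth data the results of \cite{MZ2,WZ} have no logarithmic loss, so they are not contained in ours.

\section{Proof of Theorem \ref{teo1}}\label{sec:3}

We first describe the strategy. In the natural units the vertical velocity is very large, and it cannot be treated as a perturbation. However, most of it is generated by distant layers, which slide rapidly past the point of observation. We therefore cut the fluid into layers whose boundaries follow this oscillating field, and we estimate the displacement of the boundaries through the vorticity mass in the layers. The estimate is done twice. The first run uses only the $L^p$ norm and shows that the displacements are small. With this information, the second run bounds them linearly in terms of $\omega_{\ne}$. An energy inequality then shows that a suitable distance from the shear flows is halved within a time of order $\nu^{-1/3}$, and the argument can be restarted.

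Put $\mu=\nu^{1/3}$ and
\[
\omega(t,x,y)=\mu f(\mu t,x,y/\mu)\,,\qquad u(t,x,y)=(\mu a,\mu^2F)(\mu t,x,y/\mu)\,.
\]
We call $(t,x,v)$ the arguments of $f$, and we set $g=f_{\ne}$ and $\nabla_\mu=(\mu\partial_x,\partial_v)$. Eq.~\eqref{NS} becomes
\begin{equation}\label{eqf}
\mc Lf:=\partial_tf+(v+a)\partial_xf+F\partial_vf-\partial_v^2f-\mu^2\partial_x^2f=0\,,
\qquad\partial_xa+\partial_vF=0\,.
\end{equation}
By Eq.~\eqref{BS} we have $\bar F=0$ and, for $k\ne0$ and $\beta=\mu|k|$,
\begin{gather}
\label{Fk}
\hat F(v)=-\frac\rmi2\sgn k\int\!\rmd v'\,\rme^{-\beta|v-v'|}\hat f(v')\,,\\
\label{ak}
\hat a(v)=-\frac\mu2\int\!\rmd v'\,\sgn(v-v')\,\rme^{-\beta|v-v'|}\hat f(v')\,,\\
\label{abar}
\partial_v\bar a=-\mu\bar f\,,\qquad\partial_t\bar a=-\mu\partial_v\bar f+\mu\overline{Ff}\,.
\end{gather}

Let $\eps=\min\{p,|\log\nu|\}\|f(0)\|_{L^p}$, so that Eq.~\eqref{small} reads $\eps\le c_0$. For $j\in\bb Z$ let
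\[
J_j=\bb T\times[j-3,j+3]\,,\qquad m_j(t)=\|f(t)\|_{L^2(J_j)}\,.
\]
Since $p\ge2$, we have $\|m(t)\|_{\ell^p}\le C\|f(0)\|_{L^p}$. The sequence $\rme^{-\mu|n|/2}/(1+|n|)$ has norm at most $C\min\{p,|\log\nu|\}$ in the dual space $\ell^{p'}$. Hence
\begin{equation}\label{hardy}
\sum_j\frac{\rme^{-\mu|l-j|/2}}{1+|l-j|}\,m_j(t)\le C\eps\qquad\forall\,l\in\bb Z\quad\forall\,t\ge0\,,
\end{equation}
and in particular $m_j\le C\eps$. The hypothesis of the theorem will be used only through Eq.~\eqref{hardy}.

We work on an interval of length $T\ge1$ starting at an arbitrary positive time. After a translation we call it $I=[0,T]$. We assume that
\begin{equation}\label{epsT}
\eps T^2\le\eps_1\,,
\end{equation}
with $\eps_1$ a sufficiently small absolute constant. The constants $C$ do not depend on $T$, which will be fixed at the end.

Choose a smooth nondecreasing function $\chi$ with $\chi(v)=0$ for $v\le-1/4$ and $\chi(v)+\chi(-v)=1$. The functions $\chi_j^0(v)=\chi(v-j)-\chi(v-j-1)$ form a partition of unity. Each has integral one and is symmetric about $j+\frac12$. Let $P$ be the projection on the modes $0<|k|\le1/\mu$, and define
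\[
c_j=j+\frac12+\int\!\rmd v\,\chi_j^0(v)\,\bar a(0,v)\,,\qquad F_j(t,x)=PF(t,x,j)\,.
\]
The following elementary bounds are proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:field}
For $t\in I$ and $|v-j|\le3$,
\begin{equation}\label{cj}
\Big|\bar a(t,v)+j+\frac12-c_j\Big|\le C\eps T\,,\qquad|c_{j+1}-c_j-1|\le\frac12\,.
\end{equation}
Moreover, the numbers
\[
q_j=\|F-F_j\|_{L^2(J_j)}+\bigg(\int_{j-3}^{j+3}\!\rmd v\,\sup_x|a_{\ne}|^2\bigg)^{1/2}
\]
satisfy
\begin{equation}\label{qj}
\sup_jq_j\le C\eps\,,\qquad\sum_jq_j^2\le C\|g\|^2\,.
\end{equation}
\end{lemma}

The boundaries of the layers are the curves $v=j+\Psi_j(t,x)$, where
\begin{equation}\label{Psi}
\big(\partial_t+c_j\partial_x+|D|\big)\Psi_j=F_j\,,\qquad\Psi_j(0)=0\,,
\end{equation}
and $|D|$ is the Fourier multiplier $|k|$. We set
\[
N_j=\|\partial_x\Psi_j\|\,,\qquad N=\|\partial_x\Psi\|\,,\qquad Z=\sup_j\sum_k|\hat\Psi_j|\,.
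\]
Only finitely many modes are involved, so these quantities are bounded on $I$ and $Z$ is continuous. Since $\Psi_j=P\Psi_j$,
\begin{equation}\label{bern}
\|\Psi_j\|_{L^\infty}\le\min\{Z,CN_j\}\,,\qquad
\mu\|\partial_x\Psi_j\|_{L^\infty}\le Z\,,\qquad
\mu\|\partial_x^2\Psi_j\|\le N_j\,.
\end{equation}
The vertical velocity relative to the $j$-th boundary is
\[
R_j:=F-\partial_t\Psi_j-(v+a)\partial_x\Psi_j
=F-F_j+|D|\Psi_j-(v+a-c_j)\partial_x\Psi_j\,.
\]
The large field has cancelled, and Lemma \ref{lem:field} gives
\begin{equation}\label{Rj}
\|R_j\|_{L^2(J_j)}\le C(q_j+N_j)\,.
\end{equation}

Let $T_*$ be the largest time in $I$ such that $Z\le1/4$ on $[0,T_*]$. We introduce the moving cutoffs and the mollified masses
\begin{gather*}
H_j=\chi(v-j-\Psi_j)\,,\qquad\chi_j=H_j-H_{j+1}\,,\qquad\rho_j=P\!\int\!\rmd v\,\chi_jf\,,\\
\rho_j^0=P\!\int\!\rmd v\,\chi_j^0f\,,\qquad b_j=P\!\int\!\rmd v\,[H_j-\chi(v-j)]f\,,
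\end{gather*}
so that $\rho_j=\rho_j^0+b_j-b_{j+1}$. For $t\le T_*$ all these integrands are supported in $J_j$.

\begin{lemma}\label{lem:bal}
On $[0,T_*]$ we have
\begin{equation}\label{bal}
(\partial_t+c_j\partial_x)\rho_j=\partial_x\sigma_j\,,\qquad
\sigma_j=Q_j+\partial_x^{-1}P(S_j-S_{j+1})\,,
\end{equation}
with the rough bounds
\begin{equation}\label{rough}
\|\rho_j\|+\|b_j\|+\|Q_j\|\le Cm_j\,,\qquad\|S_j\|_{L^1(\bb T)}\le C\eps(1+N_j)\,,
\end{equation}
and the fine bounds
\begin{gather}
\label{fine1}
\|b\|\le C\eps N\,,\qquad\|\rho\|\le C\big(\|g\|+\eps\|\Psi\|\big)\,,\\
\label{fine2}
\|\sigma\|\le C\big(\min\{\|g\|,\|\nabla_\mu g\|\}+\eps T\|g\|+\eps N\big)\,.
\end{gather}
\end{lemma}

\begin{proof}
Write Eq.~\eqref{eqf} in divergence form, multiply by $\chi_j$, integrate in $v$ and apply $P$. This gives Eq.~\eqref{bal} with
\begin{align*}
Q_j&=\mu^2\partial_x\rho_j-P\!\int\!\rmd v\,\big[(v+a-c_j)\chi_j+2\mu^2\partial_x\chi_j\big]f\,,\\
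S_j&=\int\!\rmd v\,\big[\chi'(v-j-\Psi_j)R_j+\chi''(v-j-\Psi_j)+\mu^2\partial_x^2H_j\big]f\,.
\end{align*}
By Eq.~\eqref{bern}, $\mu^2\|\partial_x^2H_j\|_{L^2(J_j)}\le CN_j$. Eq.~\eqref{rough} then follows from the Cauchy--Schwarz inequality, Lemma \ref{lem:field}, and Eqs.~\eqref{bern} and \eqref{Rj}.

Since $|H_j-\chi(v-j)|\le C|\Psi_j|$, we have $\|b_j\|\le Cm_jN_j$. Alternatively, splitting $f=g+\bar f$, we have $\|b_j\|\le C\|g\|_{L^2(J_j)}+Cm_j\|\Psi_j\|$. As $P$ annihilates $\bar f$, we also have $\|\rho^0\|\le C\|g\|$. This proves Eq.~\eqref{fine1}.

In $Q_j$ we decompose
\[
v+a-c_j=\Big(v-j-\frac12\Big)+\Big(\bar a+j+\frac12-c_j\Big)+a_{\ne}\,.
\]
The term with $a_{\ne}$ has norm at most $C\eps q_j$. The term with $\partial_x\chi_j$, and the error made in replacing $\chi_j$ by $\chi_j^0$ in the other two terms, have norm at most $C\eps(N_j+N_{j+1})$. After this replacement $f$ can be changed into $g$. The second term is then bounded by $C\eps T\|g\|_{L^2(J_j)}$. In the first term the weight $(v-j-\frac12)\chi_j^0$ has zero integral, so the term is bounded both by $C\|g\|_{L^2(J_j)}$ and by $C\|\partial_vg\|_{L^2(J_j)}$. Finally,
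\[
\mu^2\|\partial_x\rho\|\le C\min\{\|g\|,\mu\|\partial_xg\|\}+C\|b\|\,.
\]

Similarly, $S_j=\int\rmd v\,\chi''(v-j)f$ plus a remainder of size $C\eps(q_j+N_j)$ in $L^1(\bb T)$, and the weight $\chi''$ has zero integral. Since $\partial_x^{-1}P$ is bounded from $L^1(\bb T)$ to $L^2(\bb T)$, summing the squares over $j$ gives Eq.~\eqref{fine2}.
\end{proof}

We next express the field through the masses. Fix $0<|k|\le1/\mu$. Let $K$ be an exponentially decaying function on $\bb R$, and let $\mathrm{osc}_nK$ be its oscillation on $[n-3,n+3]$. For $v\in[l,l+1]$ we have
\begin{equation}\label{riemann}
\bigg|\int\!\rmd v'\,K(v-v')\hat f(v')-\sum_jK(l-j)\hat\rho_j\bigg|
\le C\sum_j\mathrm{osc}_{l-j}K\,\Big(\|\hat f\|_{L^2(j-3,j+3)}+|\hat b_j|\Big).
\end{equation}
To see this, insert the partition $\chi_j^0$, freeze $K$ on each piece, write $\rho_j^0=\rho_j-b_j+b_{j+1}$, and sum by parts.

For $K(s)=\rme^{-\beta|s|}$ with $\mu\le\beta\le1$,
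\begin{equation}\label{betaK}
\mathrm{osc}_nK\le C\beta\rme^{-\beta|n|}\le C\frac{\rme^{-\mu|n|/2}}{1+|n|}\,.
\end{equation}
Therefore Eq.~\eqref{Fk} can be written as
\begin{equation}\label{Fl}
\hat F_l=-\frac\rmi2\sgn k\,\bigg[\sum_{j\ne l}\rme^{-\beta|l-j|}\hat\rho_j+\hat e_l\bigg],
\end{equation}
where the remainder $e_l=Pe_l$ includes the term $j=l$ and satisfies
\begin{equation}\label{el}
\sup_l\|e_l\|\le C\eps\,,\qquad\|e\|\le C\big(\|g\|+\eps N\big)\,.
\end{equation}
The first bound follows from Minkowski's inequality and Eqs.~\eqref{hardy}, \eqref{rough} and \eqref{betaK}. The second follows from Young's inequality in $l$, at fixed $k$, and Eq.~\eqref{fine1}.

The sum in Eq.~\eqref{Fl} is large. The next lemma gains the inverse of the relative speed of two layers in each of its terms.

\begin{lemma}\label{lem:formula}
For $0<|k|\le1/\mu$ define
\[
(\mc H\phi)_l=\sum_{j\ne l}\frac{\rme^{-\beta|l-j|}}{c_l-c_j}\,\phi_j\,,\qquad
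\Theta_l=|(\mc H\hat\rho)_l|+|(\mc H\hat\sigma)_l|+|\hat e_l|\,.
\]
Then, for $t\le T_*$,
\begin{equation}\label{formula}
2|k||\hat\Psi_l(t)|\le|(\mc H\hat\rho(t))_l|+\rme^{-|k|t}|(\mc H\hat\rho(0))_l|
+\int_0^t\!\rmd s\,|k|\rme^{-|k|(t-s)}\Theta_l(s)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $z=|k|+\rmi kc_l$ and $\mc R\phi(t)=\int_0^t\rmd s\,\rme^{-z(t-s)}\phi(s)$, so that $\hat\Psi_l=\mc R\hat F_l$. By Eq.~\eqref{bal},
\[
(\partial_t+z)\hat\rho_j=\rmi k(c_l-c_j)\hat\rho_j+|k|\hat\rho_j+\rmi k\hat\sigma_j\,.
\]
Applying $\mc R$ we find
\[
\rmi k(c_l-c_j)\mc R\hat\rho_j=\hat\rho_j(t)-\rme^{-zt}\hat\rho_j(0)-\mc R\big(|k|\hat\rho_j+\rmi k\hat\sigma_j\big)\,.
\]
It remains to apply $\mc R$ to Eq.~\eqref{Fl} and to insert this identity.
\end{proof}

We can now carry out the first run.

\begin{lemma}\label{lem:first}
We have $T_*=T$.
\end{lemma}

\begin{proof}
By Eq.~\eqref{cj}, the kernel of $\mc H$ is at most $C\rme^{-\mu|l-j|/2}/(1+|l-j|)$, for every $k$. Hence Eqs.~\eqref{hardy}, \eqref{rough} and \eqref{el} show that
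\[
\Theta_l':=|(\mc H\hat\rho)_l|+|(\mc H\hat Q)_l|+|\hat e_l|
\]
has norm at most $C\eps$ in $\ell^2_k$, for all $l$ and all $t\le T_*$.

For the terms $S_j-S_{j+1}$ we sum by parts. The increments in $j$ of the kernel of $\mc H$ are at most $C(1+|l-j|)^{-2}$, so
\[
\Theta_l\le\Theta_l'+\frac C{|k|}\Sigma_l\,,\qquad
\Sigma_l:=\sum_j\frac{\|S_j\|_{L^1(\bb T)}}{(1+|l-j|)^2}\,.
\]
Let $Y=\sup_j\|N_j\|_{L^2(0,T_*)}$. By Eq.~\eqref{rough}, $\|\Sigma_l\|_{L^2(0,T_*)}\le C\eps(\sqrt T+Y)$. We take the norm of Eq.~\eqref{formula} in $L^2_t\ell^2_k$ and use Young's inequality in time. This gives $Y\le C\eps(\sqrt T+Y)$, whence $Y\le C\eps\sqrt T$.

Now we divide Eq.~\eqref{formula} by $|k|$ and sum over $k$. Since $\sum_{k\ne0}\rme^{-2|k|s}\le1/s$, the Cauchy--Schwarz inequality yields
\[
\sum_k|\hat\Psi_l(t)|\le C\eps+C\eps\int_0^t\!\frac{\rmd s}{\sqrt{t-s}}
+C\sum_{k\ne0}|k|^{-3/2}\|\Sigma_l\|_{L^2(0,T_*)}\le C\eps\sqrt T\,.
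\]
By Eq.~\eqref{epsT} we get $Z\le1/8$ on $[0,T_*]$, and the lemma follows by continuity.
\end{proof}

The bound just obtained does not decay with $g$, but it makes Eqs.~\eqref{fine1} and \eqref{fine2} available on the whole of $I$. In the second run we use them together with Hilbert's inequality in the form of Montgomery and Vaughan \cite{MV}: if the real numbers $c_j$ are at mutual distance at least $\delta$, then
\begin{equation}\label{hilbert}
\bigg|\sum_{j\ne l}\frac{\phi_j\psi_l}{c_l-c_j}\bigg|\le\frac\pi\delta\,\|\phi\|_{\ell^2}\|\psi\|_{\ell^2}\,.
\end{equation}

\begin{lemma}\label{lem:second}
Let $G=\sup_I\|g\|$. Then
\begin{equation}\label{second}
\int_I\!\rmd t\,N^2+\sup_I\|\Psi\|^2\le CTG^2\,.
\end{equation}
\end{lemma}

\begin{proof}
The function $\rme^{-\beta|n|}$ is the average of $\rme^{\rmi n\theta}$ with respect to a probability measure in $\theta$, namely a Cauchy law. Thus Eq.~\eqref{hilbert} shows that $\mc H$ is bounded on $\ell^2$, uniformly in $k$ and $\mu$. Put
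\[
X=\int_I\!\rmd t\,\big(\|\rho\|^2+\|\sigma\|^2+\|e\|^2\big)\,.
\]
By Eqs.~\eqref{fine1}, \eqref{fine2} and \eqref{el}, $X\le CTG^2+C\eps^2\int_I\rmd t\,N^2$. On the other hand, squaring Eq.~\eqref{formula} and summing over $k$ and $l$ we obtain
\[
\int_I\!\rmd t\,N^2\le C\|\rho(0)\|^2+CX\,,\qquad
\|\Psi(t)\|^2\le C\|\rho(t)\|^2+C\|\rho(0)\|^2+CX\,.
\]
Since $\|\rho(t)\|\le CG+C\eps\|\Psi(t)\|$ and $\Psi(0)=0$, all the terms containing $\eps$ can be absorbed in the left-hand sides.
\end{proof}

We now measure the distance of $f$ from the smooth shear profiles. Let $\Pi$ be a Fourier multiplier in $v$ whose symbol is smooth, even, compactly supported, takes values in $[0,1]$, and equals one on $[-1,1]$. Define
\[
d(t)^2=\|f(t)-\Pi\bar f(t)\|^2=\|g(t)\|^2+\|(1-\Pi)\bar f(t)\|^2\,,\qquad d_0=d(0)\,.
\]

\begin{proposition}\label{prop:energy}
We have
\begin{equation}\label{energy}
\sup_Id^2+\int_I\!\rmd t\,\Big(\|\nabla_\mu g\|^2+\|(1-\Pi)\bar f\|^2\Big)\le Cd_0^2\,.
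\end{equation}
\end{proposition}

\begin{proof}
Let $h(t,v)$ solve $\partial_th=\partial_v^2h$ with $h(0)=\Pi\bar f(0)$. Since $m_j\le C\eps$ and the kernel of $\Pi$ is a Schwartz function, $|\partial_v^nh|\le C\eps$ for $n\le3$. We cannot compare $f$ with $h$, because $\mc Lh=F\partial_vh$ is large. Instead, we let each piece of $h$ follow the nearest boundary. With $\varphi_j=\chi_j^0\partial_vh$, we set
\[
\tilde h(t,x,v)=h(t,v)-\sum_j\int_{v-\Psi_j(t,x)}^v\!\rmd v'\,\varphi_j(t,v')\,.
\]
By Lemma \ref{lem:first} the $j$-th term is supported in $J_j$, so
\begin{equation}\label{hh}
\|\tilde h-h\|\le C\eps\|\Psi\|\,,\qquad\|\nabla_\mu(\tilde h-h)\|\le C\eps N\,.
\end{equation}
Using $\sum_j\varphi_j=\partial_vh$, we compute
\begin{align*}
\mc L\tilde h=\sum_j\bigg[&\varphi_j(t,v-\Psi_j)R_j
-\int_{v-\Psi_j}^v\!\rmd v'\,(\partial_t-\partial_v^2)\varphi_j(t,v')\\
&+\mu^2\partial_x\big(\varphi_j(t,v-\Psi_j)\partial_x\Psi_j\big)\bigg].
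\end{align*}
Eqs.~\eqref{qj}, \eqref{bern} and \eqref{Rj} give $\|\mc L\tilde h\|\le C\eps(\|g\|+N)$. Hence, by Eq.~\eqref{second},
\[
\int_I\!\rmd t\,\|\mc L\tilde h\|\le C\eps TG\,.
\]

The function $r=f-\tilde h$ solves $\mc Lr=-\mc L\tilde h$, and $\|r(0)\|=d_0$. As the drift is divergence free,
\[
\frac12\frac{\rmd}{\rmd t}\|r\|^2+\|\nabla_\mu r\|^2\le\|r\|\,\|\mc L\tilde h\|\,,
\]
so $\|r\|\le d_0+C\eps TG$ on $I$. Now $\|g\|\le\|r\|+\|\tilde h-h\|$. Eqs.~\eqref{second} and \eqref{hh} therefore imply $G\le d_0+C\eps TG$, that is, $G\le2d_0$. Going back to the energy inequality and to Eq.~\eqref{hh}, we conclude that
\[
\sup_I\|f-h\|^2+\int_I\!\rmd t\,\|\nabla_\mu(f-h)\|^2\le Cd_0^2\,.
\]
This controls the terms of Eq.~\eqref{energy} which contain $g$. For the others we use
\[
\|(1-\Pi)(\bar f-h)\|\le\min\{\|\bar f-h\|,\|\partial_v(\bar f-h)\|\}\,,\qquad
\|(1-\Pi)h(t)\|\le\rme^{-t}d_0\,.
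\qedhere
\]
\end{proof}

Combining Eq.~\eqref{energy} with Eqs.~\eqref{epsT}, \eqref{fine1}, \eqref{fine2} and \eqref{second}, we also get
\begin{equation}\label{final}
\sup_I\|\rho\|^2+\int_I\!\rmd t\,\big(\|\sigma\|^2+\|b\|^2\big)\le Cd_0^2\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{teo1}]
We proceed in three steps.

\medskip
\noindent\textit{Step 1}. We show that
\begin{equation}\label{intd}
\int_I\!\rmd t\,d(t)^2\le C_*d_0^2\,,
\end{equation}
with $C_*\ge1$ independent of $T$. By Eq.~\eqref{bal}, with the scalar product of $L^2(\bb T)$,
\begin{equation}\label{cross}
\frac{\rmd}{\rmd t}\langle\partial_x^{-1}\rho_j,\rho_{j+1}\rangle
=(c_{j+1}-c_j)\langle\rho_j,\rho_{j+1}\rangle
+\langle\sigma_j,\rho_{j+1}\rangle-\langle\rho_j,\sigma_{j+1}\rangle\,.
\end{equation}
We divide by $c_{j+1}-c_j$, sum over $j$ and integrate over $I$. We have
\[
\sum_j\langle\rho_j,\rho_{j+1}\rangle=\|\rho\|^2-\frac12\sum_j\|\rho_j-\rho_{j+1}\|^2\,,
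\]
and the last sum is at most $C(\|\partial_vg\|^2+\|b\|^2)$, because $\chi_j^0-\chi_{j+1}^0$ has zero integral. Eqs.~\eqref{energy} and \eqref{final} then give
\[
\int_I\!\rmd t\,\|\rho\|^2\le Cd_0^2+C\int_I\!\rmd t\,\|\rho\|\|\sigma\|\,,
\qquad\text{whence}\qquad\int_I\!\rmd t\,\|\rho\|^2\le Cd_0^2\,.
\]
The Poincar\'e inequality in each layer yields $\|Pg\|\le C(\|\rho\|+\|b\|+\|\partial_vg\|)$, while $\|g-Pg\|\le\mu\|\partial_xg\|$. Together with Eqs.~\eqref{energy} and \eqref{final}, this proves Eq.~\eqref{intd}.

\medskip
\noindent\textit{Step 2}. We fix $T=8C_*$ and $c_0=\eps_1/T^2$, so that Eq.~\eqref{epsT} holds. By Eq.~\eqref{intd} there is a time in $[T/2,T]$ at which $d\le d_0/2$. Since Eq.~\eqref{hardy} is valid at all times, we can restart from there, with new speeds $c_j$ and flat boundaries.

Return to the untranslated time and start from any $t_0>0$. We obtain a sequence $t_n$ such that
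\[
\frac T2\le t_{n+1}-t_n\le T\,,\qquad d(t_n)\le2^{-n}d(t_0)\le2^{-n}\|f(0)\|\,.
\]
By Eq.~\eqref{energy}, $d\le Cd(t_n)$ on $[t_n,t_{n+1}]$. Letting $t_0\to0$ we get $\|g(t)\|\le C\rme^{-ct}\|f(0)\|$, which is Eq.~\eqref{ED}.

\medskip
\noindent\textit{Step 3}. It remains to prove Eq.~\eqref{ID}. For $k\ne0$ let $K^\pm(s)=\rme^{-\beta|s|}\mathbf 1_{\{\pm s>0\}}$, and define $F^\pm$ by $\hat F^\pm=K^\pm*\hat f$, with zero mean in $x$. By Eqs.~\eqref{Fk} and \eqref{ak},
\[
\|u_{\ne}\|^2\le C\mu^5\big(\|F^+\|^2+\|F^-\|^2\big)\,,\qquad\|\omega_0\|^2=\mu^3\|f(0)\|^2\,.
\]
Taking into account the change of time and Step 2, it suffices to show that on each interval
\begin{equation}\label{goal}
\mu\int_I\!\rmd t\,\|F^\pm\|^2\le Cd_0^2\,.
\end{equation}

For $|k|>1/\mu$ we have $\|K^\pm\|_{L^1}\le1$, so these modes contribute at most $\|g\|$ to $\|F^\pm\|$. For the other modes we use Eq.~\eqref{riemann}. Since $\sum_n\mathrm{osc}_nK^\pm\le C$, replacing $\hat F^\pm(v)$ on $[l,l+1]$ by $\sum_j\kappa_j\hat\rho_j$, with $\kappa_j=K^\pm(l-j)$, produces an error of norm at most $C(\|g\|+\|b\|)$.

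Denoting complex conjugation by a star, Eq.~\eqref{bal} gives, for $j\ne n$,
\[
\hat\rho_j\hat\rho_n^*=\frac1{c_j-c_n}\bigg[\hat\sigma_j\hat\rho_n^*-\hat\rho_j\hat\sigma_n^*
-\frac1{\rmi k}\frac{\rmd}{\rmd t}\big(\hat\rho_j\hat\rho_n^*\big)\bigg].
\]
We multiply by $\kappa_j\kappa_n$, sum, integrate in time and apply Eq.~\eqref{hilbert}. Adding the diagonal terms,
\[
\int_I\!\rmd t\,\Big|\sum_j\kappa_j\hat\rho_j\Big|^2
\le C\sum_j\kappa_j^2\bigg[|\hat\rho_j(0)|^2+|\hat\rho_j(T)|^2
+\int_I\!\rmd t\,\big(|\hat\rho_j|^2+|\hat\sigma_j|^2\big)\bigg].
\]
Finally we sum over $l$, using $\sum_lK^\pm(l-j)^2\le C/\mu$, and then over $k$. Eq.~\eqref{goal} follows from Eq.~\eqref{final} and Step 1.
\end{proof}

\section{Proof of Theorem \ref{teo2}}\label{sec:4}

We return to the original variables. Let $\phi$ be smooth and supported in $[-1,1]$, with $0\le\phi\le1$ and integral one. We take $\omega=-\theta$, with
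\[
\theta(0,x,y)=20\,w\,(1+\cos x)\,\phi(y/w)\,.
\]
Then $\|\omega_0\|_{L^p}\le Cw^{1+1/p}$. The solution decays rapidly in $y$, it satisfies $0\le\theta\le40w\le1$, and its mass $M=\int\theta=20w^2$ is constant.

Let $\psi=\Delta^{-1}\omega$, with $\bar\psi=\frac12|y|*\bar\omega$. The kinetic energy of $u_{\ne}$ is
\[
E=\frac12\|u_{\ne}\|^2=\sum_{k\ne0}\frac1{4|k|}\iint\!\rmd y\,\rmd y'\,\rme^{-|k||y-y'|}\hat\theta(y)\hat\theta(y')^*\,.
\]
Consider the Hamiltonian
\[
\mc E=\frac12\int(\psi-y^2)\,\omega
=\frac12\int y^2\theta+\frac14\iint\!\rmd y\,\rmd y'\,|y-y'|\,\bar\theta(y)\bar\theta(y')-E\,.
\]
Its functional derivative is the total stream function $\psi-y^2/2$, which is constant along the streamlines. Thus only the viscous term contributes to its variation, and
\[
\dot{\mc E}=\nu\int(\omega-1)\,\omega=\nu\int(\theta+\theta^2)\le2\nu M\,.
\]
At time zero $E\ge\rme^{-2w}M^2/8$, so
\[
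\mc E(0)\le M^2\Big(\frac1{40}+\frac w2-\frac{\rme^{-2w}}8\Big)\le-\frac{M^2}{16}\,.
\]
For $t\le w^2/(4\nu)$ it follows that $\mc E(t)\le-M^2/32$, and therefore
\begin{equation}\label{Elow}
E\ge\frac12\int y^2\theta+\frac{M^2}{32}\,.
\end{equation}

On the other hand, Minkowski's inequality gives $2\sqrt E\le\int\rmd y\,\|\theta_{\ne}(\cdot,y)\|$. The region $|y|\le160w$ contributes at most $\sqrt{320w}\,\|\omega_{\ne}\|$ to this integral. Elsewhere we use $\|\theta_{\ne}(\cdot,y)\|^2\le40w\,\bar\theta(y)$. By the Cauchy--Schwarz inequality and Eq.~\eqref{Elow}, the contribution is at most
\[
\Big(40w\int y^2\theta\Big)^{1/2}\Big(\frac2{160w}\Big)^{1/2}\le\sqrt E\,.
\]
Hence $320w\|\omega_{\ne}\|^2\ge E\ge M^2/32$, that is, $\|\omega_{\ne}\|^2\ge cw^3$. Since $\|\omega_0\|^2\le Cw^3$, the theorem is proved. \qed

\appendix

\section{Proof of Lemma \ref{lem:field}}\label{app:A}

By Eq.~\eqref{Fk} and $m_j\le C\eps$,
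\[
\|F(\cdot,v)\|\le\frac12\int\!\rmd v'\,\rme^{-\mu|v-v'|}\|f(\cdot,v')\|\le\frac{C\eps}\mu\,.
\]
The second identity in Eq.~\eqref{abar} then gives
\[
\bigg|\frac{\rmd}{\rmd t}\int\!\rmd v\,\chi_j^0\bar a\bigg|
=\mu\bigg|\int\!\rmd v\,\big(\partial_v\chi_j^0\,\bar f+\chi_j^0\,\overline{Ff}\big)\bigg|\le C\eps\,.
\]
By the first identity, the oscillation of $\bar a(t,\cdot)$ on $[j-3,j+3]$ is at most $C\mu\eps$. These two facts imply Eq.~\eqref{cj}.

Put $\beta_*=\min\{\beta,1\}$. For $|v-j|\le3$,
\[
\Big|\rme^{-\beta|v-v'|}-\mathbf 1_{\{\beta\le1\}}\rme^{-\beta|j-v'|}\Big|\le C\beta_*\rme^{-\beta_*|j-v'|}\,,
\]
so that
\[
\|F-F_j\|_{L^2(J_j)}^2\le C\sum_{k\ne0}\bigg(\int\!\rmd v'\,\beta_*\rme^{-\beta_*|j-v'|}|\hat f(v')|\bigg)^2.
\]
By Minkowski's inequality and Eqs.~\eqref{betaK} and \eqref{hardy}, the right-hand side is at most $C\eps^2$. By Jensen's inequality, its sum over $j$ is at most $C\|g\|^2$.

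Finally, Eq.~\eqref{ak} and the bound $\sum_{k\ne0}\rme^{-2|k|s}\le C\rme^{-s}/s$ give
\[
\sup_x|a_{\ne}(x,v)|\le C\int\!\rmd v'\,\frac{\mu\,\rme^{-\mu|v-v'|/2}}{\sqrt{\mu|v-v'|}}\,\|g(\cdot,v')\|\,.
\]
The integral of this kernel does not depend on $\mu$. Splitting the kernel over unit intervals and applying Young's inequality, we find a nonnegative sequence $\alpha_n$ with $\sum_n\alpha_n\le C$ such that
\[
\bigg(\int_{j-3}^{j+3}\!\rmd v\,\sup_x|a_{\ne}|^2\bigg)^{1/2}\le\sum_l\alpha_{j-l}\|g\|_{L^2(J_l)}\,.
\]
Both bounds in Eq.~\eqref{qj} follow. \qed

\begin{thebibliography}{99}

\bibitem{BGM} J.~Bedrossian, P.~Germain, N.~Masmoudi, Stability of the Couette flow at high Reynolds numbers in two dimensions and three dimensions. Bull. Amer. Math. Soc. \textbf{56} (2019).

\bibitem{BMV} J.~Bedrossian, N.~Masmoudi, V.~Vicol, Enhanced dissipation and inviscid damping in the inviscid limit of the Navier--Stokes equations near the two dimensional Couette flow. Arch. Ration. Mech. Anal. \textbf{219} (2016).

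\bibitem{BVW} J.~Bedrossian, V.~Vicol, F.~Wang, The Sobolev stability threshold for 2D shear flows near Couette. J. Nonlinear Sci. \textbf{28} (2018).

\bibitem{BCM1} P.~Butt\`a, G.~Cavallaro, C.~Marchioro, Long time evolution of concentrated vortex rings with large radius. arXiv:2405.06518.

\bibitem{BCM2} P.~Butt\`a, G.~Cavallaro, C.~Marchioro, Leapfrogging vortex rings as scaling limit of Euler equations. SIAM J. Math. Anal. \textbf{57} (2025).

\bibitem{DMS} J.~Dolbeault, C.~Mouhot, C.~Schmeiser, Hypocoercivity for linear kinetic equations conserving mass. Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame, R.~Sentis, Regularity of the moments of the solution of a transport equation. J. Funct. Anal. \textbf{76} (1988).

\bibitem{LMZ1} H.~Li, N.~Masmoudi, W.~Zhao, A dynamical approach to the study of instability near Couette flow. Comm. Pure Appl. Math. \textbf{77} (2024).

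\bibitem{LMZ2} H.~Li, N.~Masmoudi, W.~Zhao, Asymptotic stability of two-dimensional Couette flow in a viscous fluid. Preprint (2022).

\bibitem{LZ} Z.~Lin, C.~Zeng, Inviscid dynamical structures near Couette flow. Arch. Ration. Mech. Anal. \textbf{200} (2011).

\bibitem{MP} C.~Marchioro, M.~Pulvirenti, Vortices and localization in Euler flows. Comm. Math. Phys. \textbf{154} (1993).

\bibitem{MZ1} N.~Masmoudi, W.~Zhao, Enhanced dissipation for the 2D Couette flow in critical space. Comm. Partial Differential Equations \textbf{45} (2020).

\bibitem{MZ2} N.~Masmoudi, W.~Zhao, Stability threshold of two-dimensional Couette flow in Sobolev spaces. Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{39} (2022).

\bibitem{MV} H.~L.~Montgomery, R.~C.~Vaughan, Hilbert's inequality. J. London Math. Soc. (2) \textbf{8} (1974).

\bibitem{WZ} D.~Wei, Z.~Zhang, Nonlinear enhanced dissipation and inviscid damping for the 2D Couette flow. Tunis. J. Math. \textbf{5} (2023).

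\end{thebibliography}

\end{document}
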